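\documentclass[a4paper,reqno,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Empty}[Theorem]{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\diff}{\mathop{}\mathopen{}\mathrm{d}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bmm}{\mathbf{m}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{On the flexibility of H\"older symplectic embeddings}
\author{Claude}
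\date{Autonomous unpublished manuscript}

\begin{abstract}
  The equation $f^*\omega=\omega$ makes sense for $\alpha$-H\"older
  maps of $\R^{2n}$ when $\alpha>1/2$. We show that, for $n\geq16$ and
  $\alpha<1-10/(n+5)$, every smooth embedding of a $2n$-ball in
  $\R^{2n}$ is a uniform limit of injective $\alpha$-H\"older
  solutions. Hence, for every $\alpha<1$, Gromov's non-squeezing
  theorem, the Eliashberg--Gromov theorem and Liouville's theorem all
  fail in the $\alpha$-H\"older class in high dimension. Conversely,
  injective solutions preserve volume when $\alpha>1-1/(n+2)$. The
  critical exponent is therefore at a distance of exact order $1/n$
  from $1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth embedding of a domain of $\R^{2n}$ in $\R^{2n}$ that
preserves the form $\omega=\sum_j\diff p_j\wedge\diff q_j$ is subject
to well-known constraints. It preserves volume, by Liouville's
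theorem. It cannot send a ball into a thinner symplectic cylinder
\cite{Gro85}. A smooth embedding that is a uniform limit of such maps
again preserves $\omega$ \cite{Eli,Gro86}. None of the first two
conclusions involves a derivative, and one may ask how much regularity
they require.

The hypothesis itself requires little. By the work of L.~C.~Young
\cite{You} and R.~Z\"ust \cite{Zus}, the product of the differentials
of two $\alpha$-H\"older functions is defined when $\alpha>1/2$.
Ph.~Bouafia \cite{Bou} turned such products into an exterior calculus
in every degree and codimension. We thus call an $\alpha$-H\"older map
$f$ \emph{symplectic} when
\begin{equation}
  \label{eq:symp}
  f^*\omega=\sum_{j=1}^n\diff(p_j\circ f)\wedge\diff(q_j\circ f)=\omega .
\end{equation}
This is an identity of distributions. For Lipschitz maps it is the
almost everywhere condition used, for instance, by V.~Humili\`ere
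\cite{Hum}. It should not be confused with the condition of being a
uniform limit of smooth symplectic maps, which is the usual one in
$C^0$ symplectic topology.

The isometric embedding problem suggests what to expect. There, the
flexibility discovered by J.~Nash and N.~Kuiper \cite{Nas,Kui}
persists in $C^{1,\alpha}$ for small $\alpha$, whereas positively
curved spheres in $\R^3$ are rigid for $\alpha>2/3$, see \cite{CDS}.
One could likewise expect symplectic rigidity to return above some
universal exponent smaller than $1$. We prove that it does not. Let
$\alpha_n$ be the supremum of the exponents $\alpha$ such that
\emph{every} smooth embedding of a closed $2n$-ball in $\R^{2n}$ is a
uniform limit of injective $\alpha$-H\"older symplectic maps. Our main
result, Theorem~\ref{thm:main}, gives
\begin{equation}
  \label{eq:bounds}
  1-\frac{10}{n+5}\;\leq\;\alpha_n\;\leq\;1-\frac1{n+2}
  \qquad\text{for all }n\geq16 .
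\end{equation}
In particular, for any $\alpha<1$ and all large $n$, a huge ball has
an $\alpha$-H\"older symplectic embedding into a tiny one.

The upper bound is a Liouville theorem. Applied directly, the calculus
of \cite{Bou} pulls back a form of top degree when
$\alpha>2n/(2n+1)$. Under \eqref{eq:symp} we show that it suffices to
pull back forms of degree at most $n+1$. The exponent $(n+1)/(n+2)$
and the use of the Lefschetz isomorphism go back to M.~Gromov's
obstruction to H\"older embeddings in Heisenberg groups \cite{Gro96},
see also \cite{HMS}. The additional point here is that $f^*$ preserves
primitive forms of all degrees.

The lower bound is the larger part of the work. The closest earlier
constructions concern horizontal maps. S.~Wenger and R.~Young
\cite{WY} obtained maps of degree one from $\R^3$ to the first
Heisenberg group, with any exponent below $2/3$, by composing rescaled
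copies of a single map. These maps are far from injective.
A.~Schikorra \cite{Sch} used Nash's method to solve Pfaffian equations
with exponents between $1/2$ and $2/3$, and obtained embeddings in
positive codimension. We need injectivity in codimension zero,
together with exponents close to $1$.

We borrow the self-similar scheme of \cite{WY}, and prove injectivity
by an expansion argument in the manner of M.~Shub \cite{Shu}. Two
ingredients make this possible. The first is a periodic corrugation of
a Heisenberg group that is a \emph{diffeomorphism} and makes the
vertical direction horizontal. It also keeps horizontal a flag that
records the directions stretched during the previous $k-1$ steps, and
this yields the exponent $(k+1)/(k+2)$. The second is a way of
confining all corrugations to the leaves of an isotropic foliation of
the source, so that the right-hand side of \eqref{eq:symp} does not
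interfere with injectivity.

After the preliminaries, Section~\ref{sec:liouville} proves the upper
bound. Sections~\ref{sec:corr} to~\ref{sec:iso}, which do not depend
on it, contain the construction. The results are assembled in
Section~\ref{sec:main}.

\section{Preliminaries}

\begin{Empty}[Notations]
  The coordinates of $\R^{2n}$ are $q_1,\dots,q_n,p_1,\dots,p_n$. We
  put $\lambda=\sum_jp_j\diff q_j$ and $\omega=\diff\lambda$. The
  symbol $\ball$ denotes a closed ball of $\R^{2n}$, of any radius. We
  write $\Lip^\alpha$ for the space of $\alpha$-H\"older maps, always
  with respect to Euclidean distances, and $1/2<\alpha<1$ throughout.
  If $X$ is a tangent vector and $a$ a vector-valued function, $Xa$
  means $\diff a(X)$. Constants denoted by $C$ are allowed to change
  from one occurrence to the next.
\end{Empty}

\begin{Empty}[Pullback by a H\"older map]
  We recall a standard mollification argument, compare
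  \cite{CDS,HMS}. Let $U\subset\R^{2n}$ be open, let
  $f\colon U\to\R^{2n}$ be locally $\alpha$-H\"older, and set
  $\kappa=1-\alpha$. The mollifications $f_\varepsilon$ satisfy
  $|Df_\varepsilon|+|\partial_\varepsilon f_\varepsilon|\leq
  C\varepsilon^{-\kappa}$ on compact sets. For a smooth $m$-form
  $\eta$, Cartan's formula reads
  \[
  \partial_\varepsilon(f_\varepsilon^*\eta)
  =\diff(I_\varepsilon\eta)+I_\varepsilon(\diff\eta),\qquad
  I_\varepsilon\eta=(\eta\circ f_\varepsilon)
  (\partial_\varepsilon f_\varepsilon,Df_\varepsilon\,\cdot\,,\dots,
  Df_\varepsilon\,\cdot\,),
  \]
  and $|I_\varepsilon\eta|\leq C\varepsilon^{-m\kappa}$. Suppose that
  $(m+1)\kappa<1$, or that $\eta$ is closed and $m\kappa<1$. Then
  $f_\varepsilon^*\eta$ has a distributional limit $f^*\eta$. The
  forms $A_\varepsilon\eta=\int_0^\varepsilon I_t\eta\diff t$ are
  continuous, and on compact sets
  \begin{equation}
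    \label{eq:homotopy}
    f_\varepsilon^*\eta-f^*\eta
    =\diff(A_\varepsilon\eta)+A_\varepsilon(\diff\eta),\qquad
    |A_\varepsilon\eta|\leq C\varepsilon^{1-m\kappa}.
  \end{equation}
  The constant depends on $f$ only through its local H\"older norms.
  By the continuity statement in \cite[Theorem~6.1]{Bou}, this
  pullback agrees with the one given by exterior products of
  fractional charges. We shall only use \eqref{eq:homotopy}.

  The map $f$ is \emph{symplectic} if $f^*\omega=\omega$. An
  \emph{$\alpha$-H\"older symplectic embedding} of $\ball$ is an
  injective map in $\Lip^\alpha(\ball;\R^{2n})$ that is symplectic in
  the interior.
\end{Empty}

\begin{Lemma}
  \label{lem:closure}
  If smooth maps $f_\nu$ converge to $f$ in $\Lip^\alpha$, then
  $f_\nu^*\omega\to f^*\omega$ as distributions.
\end{Lemma}

\begin{proof}
  By \eqref{eq:homotopy}, $(f_\nu)_\varepsilon^*\omega\to
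  f_\nu^*\omega$ as $\varepsilon\to0$, uniformly in $\nu$ on each test
  form. For fixed $\varepsilon$, the maps $(f_\nu)_\varepsilon$
  converge smoothly to $f_\varepsilon$.
\end{proof}

\begin{Lemma}
  \label{lem:product}
  Let $\sigma_\varepsilon$ be smooth forms such that
  $\sigma_\varepsilon=\diff\tau_\varepsilon$, where $\tau_\varepsilon$
  is continuous and locally $O(\varepsilon^{1-l\kappa})$. Let $\eta$
  be a smooth $m$-form. If $(l+m+1)\kappa<1$, or if $\eta$ is closed
  and $(l+m)\kappa<1$, then
  $\sigma_\varepsilon\wedge f_\varepsilon^*\eta\to0$ as distributions.
\end{Lemma}

\begin{proof}
  We have $\sigma_\varepsilon\wedge f_\varepsilon^*\eta
  =\diff(\tau_\varepsilon\wedge f_\varepsilon^*\eta)\pm
  \tau_\varepsilon\wedge f_\varepsilon^*\diff\eta$. The two products on
  the right are $O(\varepsilon^{1-(l+m)\kappa})$ and
  $O(\varepsilon^{1-(l+m+1)\kappa})$.
\end{proof}

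We also need Gromov's convex integration theorem: an open ample
differential relation of first order that has a formal solution has a
genuine solution, see \cite[2.4.3]{Gro86} or
\cite[Section~18.4]{EM}. It enters only through the following
consequence.

\begin{Lemma}
  \label{lem:imm}
  Let $X_1,\dots,X_r$ be pointwise independent vector fields on a
  manifold. There is a smooth map $a$ from this manifold to $\R^{r+1}$
  such that $X_1a,\dots,X_ra$ are independent at every point.
\end{Lemma}

\begin{proof}
  The relation is open, and a formal solution sends the $X_j$ to
  distinct basis vectors. Let $E$ be the span of the $X_j$ at a point.
  A principal subspace consists of the linear maps with a prescribed
  restriction to a tangent hyperplane $H$. If $E\subset H$, or if the
  restriction is not injective on $E\cap H$, the relation contains all
  of this subspace or none of it. Otherwise it is the complement of an
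  affine subspace of codimension $2$. Hence it is ample.
\end{proof}

\section{Liouville's theorem for H\"older maps}
\label{sec:liouville}

\begin{Empty}[Primitive forms]
  A constant $m$-form $\beta$ on $\R^{2n}$, with $m\leq n$, is
  \emph{primitive} if $\omega^{n+1-m}\wedge\beta=0$. We use three
  classical facts, see \cite[Section~17.2]{FH} and
  \cite[Section~1.2]{Huy}.
  \begin{itemize}
  \item[(A)] Multiplication by $\omega^j$ is an isomorphism from
    degree $n-j$ to degree $n+j$.
  \item[(B)] A constant form of degree at most $n$ is the sum of a
    primitive form and a multiple of $\omega$.
  \item[(C)] The primitive $m$-forms are an irreducible representation
    of the symplectic group. They are therefore spanned by the images
    of $\diff q_1\wedge\dots\wedge\diff q_m$ under that group.
  \end{itemize}
\end{Empty}

\begin{Theorem}
  \label{thm:liouville}
  Let $\alpha>(n+1)/(n+2)$ and let $f\colon U\to\R^{2n}$ be locally
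  $\alpha$-H\"older and symplectic. For every open set $O\Subset U$
  and every $\varphi\in C_c^\infty(\R^{2n}\setminus f(\partial O))$,
  \begin{equation}
    \label{eq:degree}
    \int_O\varphi(f(x))\diff x
    =\int_{\R^{2n}}\varphi(y)\deg(f,O,y)\diff y .
  \end{equation}
  In particular, if $f$ is injective, it preserves Lebesgue measure.
\end{Theorem}

\begin{proof}
  Since $(n+2)\kappa<1$, the pullback $f^*$ is defined in degrees at
  most $n+1$. It commutes with $\diff$ in that range, and
  $\spt f^*\eta\subset f^{-1}(\spt\eta)$. Lemma~\ref{lem:product}
  applies with $l=2$ to
  $\sigma_\varepsilon=f_\varepsilon^*\omega-\omega=\diff(A_\varepsilon\omega)$
  and gives
  \begin{equation}
    \label{eq:L}
    f^*(\omega\wedge\eta)=\omega\wedge f^*\eta
    \qquad\text{if }\deg\eta\leq n-1 .
  \end{equation}

  We claim that, for every primitive $m$-form $\beta$ and every smooth
  form $\eta$ of degree at most $n+1-m$,
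  \begin{equation}
    \label{eq:prim}
    \omega^{n+1-m}\wedge f^*(\beta\wedge\eta)=0 .
  \end{equation}
  For a given $\beta$ it is enough to treat $\eta=1$. Indeed, we then
  have
  \[
  \omega^{n+1-m}\wedge f_\varepsilon^*\beta
  =\diff(\omega^{n+1-m}\wedge A_\varepsilon\beta),
  \]
  and Lemma~\ref{lem:product} with $l=m$ gives the general case.

  We argue by descending induction on $m$. If $m=n$, then
  $\omega\wedge\beta=0$, so that
  \[
  \omega\wedge f_\varepsilon^*\beta
  =-(f_\varepsilon^*\omega-\omega)\wedge f_\varepsilon^*\beta .
  \]
  This tends to $0$ by the closed case of Lemma~\ref{lem:product}. Let
  $m<n$. By (C), we may assume that
  $\beta=\diff q_1\wedge\dots\wedge\diff q_m$ in suitable linear
  symplectic coordinates of the target. Then
  $\omega\wedge\beta=\sum_{j>m}\diff p_j\wedge(\diff q_j\wedge\beta)$,
  and each $\diff q_j\wedge\beta$ is primitive of degree $m+1$. The
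  induction hypothesis, with $\eta=\diff p_j$, yields
  $\omega^{n-m}\wedge f^*(\omega\wedge\beta)=0$. Together with
  \eqref{eq:L}, this proves the claim.

  We now extend $f^*$ to all degrees. Put $Q=f^*$ in degrees at most
  $n$ and, using (A),
  \[
  Q(\omega^j\wedge\eta)=\omega^j\wedge f^*\eta
  \qquad\text{for }1\leq j\leq n\text{ and }\deg\eta=n-j .
  \]
  By \eqref{eq:L}, $Q=f^*$ in degree $n+1$ as well, so
  $Q\diff=\diff Q$ on forms of degree at most $n$. If $1\leq j\leq n-1$
  and $\deg\eta=n-j$, use (B) to write
  $\diff\eta=\eta_0+\omega\wedge\eta_1$, where $\eta_0$ is a
  combination of primitive forms with smooth coefficients. Then
  $\omega^j\wedge\eta_0=0$, and $\omega^j\wedge f^*\eta_0=0$ by
  \eqref{eq:prim}. Hence, by \eqref{eq:L},
  \[
  Q\diff(\omega^j\wedge\eta)=\omega^{j+1}\wedge f^*\eta_1
  =\omega^j\wedge f^*\diff\eta=\diff Q(\omega^j\wedge\eta).
  \]
  Thus $Q$ is a cochain map. It satisfies
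  $\spt Q\eta\subset f^{-1}(\spt\eta)$, and $Q\varphi=\varphi\circ f$
  on functions.

  Let $W$ be a component of $\R^{2n}\setminus f(\partial O)$ and
  $O'=O\cap f^{-1}(W)$, so that $f\colon O'\to W$ is proper. Smooth
  forms on $W$ and distributional forms on $O'$ are fine resolutions
  of the constant sheaves. By the preceding paragraph, $Q$ is a
  morphism of these resolutions over $f$ that extends the pullback of
  locally constant functions. Such a morphism induces the topological
  pullback $H_c^{2n}(W;\R)\to H_c^{2n}(O';\R)$, see
  \cite[Section~II.8]{Bre}. So for $\varphi\in C_c^\infty(W)$ the
  integral of $Q(\varphi\,\omega^n)=(\varphi\circ f)\,\omega^n$ over
  $O'$ is the degree times the integral of $\varphi\,\omega^n$. This
  is \eqref{eq:degree}.

  If $f$ is injective, $f(O)$ is open and the degree is $\pm1$ on it.
  Formula \eqref{eq:degree} then forces the sign $+$ and shows that
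  $f$ preserves measure.
\end{proof}

\section{Invertible corrugations of a Heisenberg group}
\label{sec:corr}

\begin{Empty}[Heisenberg groups]
  Let $(V,\Omega)$ be a symplectic vector space with a fixed Darboux
  basis. Its Heisenberg group is $G=V\times\R$, with the law
  \[
  (v,z)\cdot(v',z')=\bigl(v+v',z+z'+\tfrac12\Omega(v,v')\bigr).
  \]
  We identify $v\in V$ with $(v,0)$, and write $\bar x$ for the
  $V$-component of $x\in G$. The form
  $\theta=\diff z-\frac12\Omega(v,\diff v)$ is left invariant, and
  $\diff\theta=-\Omega$. Tangent vectors are always identified, by
  left translation, with elements of the Lie algebra $V\oplus\R Z$.
  Their two components are given by $\diff\bar x$ and $\theta$. We use
  the left invariant Riemannian metric for which the Darboux basis and
  $Z$ are orthonormal. For smooth maps $F$ and $(v,w)$ with values in
  $G$, a direct computation gives
  \begin{equation}
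    \label{eq:theta}
    \bigl(F\cdot(v,w)\bigr)^*\theta
    =F^*\theta+\Omega(\diff\bar F,v)+\diff w-\tfrac12\Omega(v,\diff v).
  \end{equation}
  The subgroup $\Gamma=(2\Z)^{\dim V}\times\Z$ is cocompact. A map
  defined on $G$, possibly with parameters, is \emph{periodic} if it
  is invariant under left translation by $\Gamma$.
\end{Empty}

\begin{Empty}[Active directions and flags]
  \label{e:flags}
  Fix an integer $k\geq1$. We assume that the Darboux basis splits $V$
  into three $\Omega$-orthogonal symplectic subspaces,
  \[
  V=\CC^{2k}\oplus(T\oplus T^*)\oplus V'',
  \]
  where $\Omega(u,u')=\operatorname{Im}\sum_j\overline{u_j}u_j'$ on
  $\CC^{2k}$, and $T$, $T^*$ are dual isotropic coordinate subspaces of
  dimension $k+1$. Let $T_1,\dots,T_{k+1}$ be the basis of $T$, and
  $t_1,\dots,t_{k+1}$ the corresponding coordinate functions on $G$.
  All displacements will take place in the normal subgroup $B$ with
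  Lie algebra
  \[
  \frb=\CC^{2k}\oplus T\oplus\R Z,\qquad\dim\frb=5k+2 .
  \]
  Note that $T$ is central in $\frb$.

  For $h_0>0$, consider the compact parameter space
  \[
  \Xi=\mathrm U(2k)\times\{h\in T^{k-1}:|h|\leq h_0\}.
  \]
  A point $\xi=(e,h)$ consists of a unitary frame $e_1,\dots,e_{2k}$
  and of vectors $h_1,\dots,h_{k-1}\in T$. It determines the commuting
  vectors
  \[
  \ell_0=Z,\qquad\ell_l=e_l+h_l\quad(1\leq l\leq k-1).
  \]
\end{Empty}

\begin{Proposition}
  \label{prop:corr}
  There are $h_0>0$ and smooth periodic maps
  \[
  g\colon G\times\Xi\to B,\qquad
  (e',h')\colon G\times\Xi\to\mathrm U(2k)\times T^{k-1}
  \]
  such that the maps $\Phi_\xi(x)=x\cdot g(x,\xi)$ satisfy the
  following:
  \begin{itemize}
  \item[(A)] $\Phi_\xi$ is a diffeomorphism of $G$;
  \item[(B)] $\Phi_\xi^*\theta(\ell_l)=0$ for $0\leq l\leq k-1$;
  \item[(C)] for $1\leq l\leq k-1$, the vector
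    $D\Phi_\xi(\ell_{l-1})$ is a real combination of
    $e_1'+h_1',\dots,e_l'+h_l'$.
  \end{itemize}
\end{Proposition}

We first obtain (B) with a map that need not be injective, but is a
submersion modulo $T$. Large circles parametrized by the $t_j$ make
this property robust. A displacement along $T$ then restores
injectivity without affecting (B).

\begin{proof}
  Call a map $\Theta(x)=x\cdot g(x)$, with $g$ periodic and
  $B$-valued, \emph{transverse} if $D\Theta(\frb)+T=\frb$ at every
  point.

  \emph{Step 1: a family of transverse maps.} Let $F$ be the complex
  span of $e_k,\dots,e_{2k}$. It has the periodic real frame
  \[
  \bn_j=\exp(2\pi it_j)\,e_{k-1+j},\qquad\bmm_j=i\,\bn_j
  \qquad(1\leq j\leq k+1).
  \]
  Let $R>0$ be such that $\pi R^2$ is an integer. To periodic maps
  $a,b$ with values in $\R^{k+1}$ we associate
  $\Theta[a,b](x)=x\cdot(v,w)$, where
  \[
  v=\sum_j\bigl((R+a_j)\bn_j+b_j\bmm_j\bigr),\qquad
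  w=\frac12\sum_j(R+a_j)b_j .
  \]
  With $\xi$ held fixed, differentiation and \eqref{eq:theta} give
  \begin{align}
    \diff v&=\sum_j(\diff a_j-2\pi b_j\diff t_j)\,\bn_j
    +\sum_j\bigl(\diff b_j+2\pi(R+a_j)\diff t_j\bigr)\,\bmm_j,
    \label{eq:dv}\\
    \Theta[a,b]^*\theta&=\theta+\Omega(\diff\bar x,v)+b\cdot\diff a
    -\pi\sum_j\bigl((R+a_j)^2+b_j^2\bigr)\diff t_j .
    \label{eq:pull}
  \end{align}

  Apply Lemma~\ref{lem:imm} on the compact manifold
  $(\Gamma\backslash G)\times\mathrm U(2k)$ to the $k$ vector fields
  $Z,e_1,\dots,e_{k-1}$, which are tangent to the first factor. We get
  a periodic map $a^0$ to $\R^{k+1}$. Let $b^0$ be the solution of
  least norm of
  \[
  b^0\cdot Za^0=-1,\qquad b^0\cdot e_la^0=0\quad(1\leq l\leq k-1).
  \]
  The map $\sigma(v,z)=(v,z-\pi R^2\sum_jt_j)$ is an automorphism of
  $G$ that preserves $\Gamma$. Its differential fixes
  $\CC^{2k}\oplus\R Z$ and sends $T_j'=T_j+\pi R^2Z$ to $T_j$. For
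  $\Lambda\geq1$, put
  \[
  a=\Lambda^{-1}a^0\circ\sigma,\qquad b^1=\Lambda\,b^0\circ\sigma .
  \]
  The map $a$ and its derivatives along $\bn_j,\bmm_j,T_j'$ are
  $O(\Lambda^{-1})$. For $b^1$ they are $O(\Lambda)$. The implied
  constants depend neither on $\Lambda$ nor on $R$.

  We claim that, for suitable $\Lambda$ and $R$, the map
  $\Theta[sa,sb^1]$ is transverse for all $s\in[0,1]$ and all frames
  $e$. Its differential is the identity modulo $F\oplus\R Z$. So it
  suffices to show that the images of the $2k+3$ vectors
  $(\bn_j)_j$, $(T_j')_j$, $\bmm_1$ span $F\oplus\R Z$ modulo $T$.
  Form the matrix with these images as columns. As rows, take the
  $\bn_j$-components, the $\bmm_j$-components divided by $R$, and the
  $Z$-component divided by $R$. By \eqref{eq:dv} and \eqref{eq:pull},
  this matrix is
  \[
  \begin{pmatrix}
    I+O(\Lambda^{-1})&O(\Lambda)&O(\Lambda^{-1})\\
    0&2\pi I&0\\
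    0&O(\Lambda^{-1})&-1
  \end{pmatrix}+O\Bigl(\frac{\Lambda^2}R\Bigr).
  \]
  For the last row we used $\Omega(\bn_j,v)=sb^1_j$,
  $\Omega(T_j,v)=0$ and $\Omega(\bmm_1,v)=-R-sa_1$, and the fact that
  $\theta(T_j')=\pi R^2$ cancels the leading part of the last term of
  \eqref{eq:pull}. The first matrix has determinant
  $-(2\pi)^{k+1}\det(I+O(\Lambda^{-1}))$. Fixing first $\Lambda$ and
  then $R$ large proves the claim.

  \emph{Step 2: horizontality.} Since $\Omega(\ell_l,F)=0$ for
  $l\geq1$, formula \eqref{eq:pull} shows that $\Theta[a,b]^*\theta$
  vanishes on $\ell_0,\dots,\ell_{k-1}$ if and only if
  \[
  b\cdot Za=-1,\qquad
  b\cdot\ell_la=\pi\sum_j\bigl((R+a_j)^2+b_j^2\bigr)t_j(h_l)
  \quad(1\leq l\leq k-1).
  \]
  No derivative of $b$ occurs. When $h=0$ the system is linear of rank
  $k$, and $b^1$ solves it. We look for $b-b^1$ in the span of
  $Za,e_1a,\dots,e_{k-1}a$. By the implicit function theorem and
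  compactness, there are $h_0>0$ and a smooth periodic solution $b$ on
  $G\times\Xi$ that equals $b^1$ when $h=0$. After decreasing $h_0$,
  all the maps $\Theta[sa,sb]$, $s\in[0,1]$, are transverse.

  The maps $x\mapsto x\cdot(sR\sum_j\bn_j)$ are also transverse,
  because their differentials restrict to unipotent automorphisms of
  $\CC^{2k}\oplus\R Z$. Concatenating the two paths and
  reparametrizing, we get a path $(\Theta_s)_{s\in[0,1]}$ of transverse
  maps from the identity to $\Theta_1=\Theta[a,b]$, smooth in
  $(s,\xi)$.

  \emph{Step 3: invertibility.} We use Moser's method \cite{Mos}. Let
  $Y_s(x)$ be the vector of least norm in $\frb$ such that
  \[
  \partial_s\Theta_s(x)+D\Theta_s(Y_s(x))\in T .
  \]
  It exists by transversality, and is smooth and periodic. Its flow
  $\psi_s$ is therefore globally defined, commutes with $\Gamma$ and
  preserves each coset of $B$. The curve
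  $s\mapsto\Theta_s(\psi_s(x))$ is tangent to $T$, so
  $\Theta_1(\psi_1(x))\in x\cdot T$. Set $\Phi_\xi=\psi_1^{-1}$. This
  is a diffeomorphism of the required form, and
  $\Phi_\xi=\Theta_1\cdot c$ for some smooth $T$-valued map $c$. As
  $T$ is $\Omega$-orthogonal to $\CC^{2k}\oplus T$, formula
  \eqref{eq:theta} shows that $\Phi_\xi^*\theta$ and
  $\Theta_1^*\theta$ agree on $\frb$. This proves (A) and (B).

  \emph{Step 4: the new flag.} For $1\leq l\leq k$, the vector
  $D\Phi_\xi(\ell_{l-1})$ lies in $\CC^{2k}\oplus T$ by (B). Let $u_l$
  be its component in $\CC^{2k}$. The form $\Phi_\xi^*\theta$ vanishes
  on the commuting vector fields $\ell_0,\dots,\ell_{k-1}$, hence so
  does its differential. Thus $\Omega(u_l,u_{l'})=0$, that is, the
  Hermitian products of $u_1,\dots,u_k$ are real. Moreover
  \[
  u_1=\sum_j(Za_j+iZb_j)\,\bn_j\in F,\qquad u_{l+1}\in e_l+F .
  \]
  Since $Za\neq0$, the normalization of $Za+iZb$ is a point of
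  $S^{2k+1}$ different from $(i,0,\dots,0)$. The bundle
  $\mathrm U(k+1)\to S^{2k+1}$ has a smooth section away from that
  point. We can therefore complete $u_1$ to a complex basis
  $u_1,u_{k+1},\dots,u_{2k}$ of $F$, smoothly and periodically.

  Now $u_1,\dots,u_{2k}$ is a complex basis of $\CC^{2k}$. Let $e'$ be
  its Gram--Schmidt orthonormalization. For $l\leq k-1$, the vector
  $e_l'$ is a \emph{real} combination of $u_1,\dots,u_l$. Define
  $h_l'$ by requiring that $e_l'+h_l'$ be the same combination of
  $D\Phi_\xi(\ell_0),\dots,D\Phi_\xi(\ell_{l-1})$. These relations are
  triangular and invertible, which gives (C).
\end{proof}

\section{Iterating the corrugation}
\label{sec:iter}

\begin{Empty}[The renormalization map]
  We keep the setting of~\ref{e:flags} and assume further that
  $V''=V'\oplus(\R^N_u\oplus\R^N_y)$, the form on the last summand
  being $\diff u\wedge\diff y$. Let $0<\eta\leq1/(2k+2)$, let $M$ be
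  large, and put $\mu=M^{1/(k+1)}$. Let $\delta$ be the automorphism
  of $G$ that multiplies each summand by the following factor:
  \[
  \begin{array}{c|c|c|c|c|c}
    \CC^{2k}\oplus V'&T&T^*&\R^N_u&\R^N_y&\R Z\\ \hline
    \rule{0pt}{2.6ex}M&M^{1-\eta}&M^{1+\eta}&M^{1+2\eta}&M^{1-2\eta}&M^2
  \end{array}
  \]
  The $y$-directions are expanded less than any direction of $\frb$.
  For $M$ large, the formula
  \[
  \Psi(x,\xi)=\bigl(\delta\Phi_\xi(x),\,e'(x,\xi),\,M^{-\eta}h'(x,\xi)\bigr)
  \]
  defines a smooth map from $G\times\Xi$ to itself. In this section,
  constants denoted by $C$ do not depend on $M$.

  Fix a Riemannian metric on $\Xi$. We measure a tangent vector
  $(X,\dot\xi)$ at $(x,\xi)$ with the norm
  \[
  \|(X,\dot\xi)\|=\inf\Bigl\{\sum_{l=0}^{k-1}\mu^l|c_l|+\mu^k|v| :
  X=\sum_{l=0}^{k-1}c_l\ell_l+v,\ v\in V\Bigr\}+\mu^k|\dot\xi| .
  \]
  For each $M$, it is uniformly equivalent to the Riemannian norm.
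\end{Empty}

Although $\delta$ stretches $Z$ by $M^2$, the next lemma shows that
$\Psi$ stretches much less.

\begin{Lemma}
  \label{lem:norm}
  For this norm, $\|D\Psi\|\leq CM\mu$.
\end{Lemma}

\begin{proof}
  It suffices to bound the image of $\ell_l$ by $CM\mu^{l+1}$, and the
  image of a unit vector of $V$, or of a unit tangent vector to $\Xi$,
  by $CM\mu^{k+1}=CM^2$. By periodicity, $g$, $e'$, $h'$ and their
  derivatives are bounded. In all cases, the $\Xi$-component of the
  image therefore contributes at most $C\mu^k\leq CM$. We turn to the
  $G$-component.

  Let $\ell_j^+$ be the vectors attached to the point $\Psi(x,\xi)$.
  Then $\delta(e_j'+h_j')=M\ell_j^+$. If $l\leq k-2$,
  Proposition~\ref{prop:corr}(C) shows that
  $\delta D\Phi_\xi(\ell_l)$ is a combination of
  $M\ell_1^+,\dots,M\ell_{l+1}^+$. The coefficients are bounded because
  $e'$ is orthonormal, so the norm is at most $CM\mu^{l+1}$. If
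  $l=k-1$, then $D\Phi_\xi(\ell_l)$ is a bounded vector of
  $\CC^{2k}\oplus T$ by (B), and its image under $\delta$ has norm at
  most $CM\mu^k$. In the remaining cases, the $Z$-component of the
  image is at most $CM^2$, and its $V$-component has length at most
  $CM^{1+2\eta}\leq CM\mu$. The norm is then at most $CM^2$.
\end{proof}

\begin{Proposition}
  \label{prop:iter}
  Let $n\geq3k+2$ and $\alpha<(k+1)/(k+2)$. There is a linear subspace
  $E\subset\R^{2n}$ of dimension $5k+2$ with the following property.
  Let $K$ be a closed ball, let $\gamma$ be a smooth $1$-form that
  vanishes on $E$ at each point of $K$, and let $\varepsilon>0$. Then
  there are smooth maps $f_\nu\colon K\to\R^{2n}$ such that
  \begin{itemize}
  \item[(A)] $f_\nu$ converges in $\Lip^\alpha(K)$ to a map $f$ with
    $|f(x)-x|\leq\varepsilon$ on $K$;
  \item[(B)] $f_\nu^*\omega\to\diff\gamma$ as distributions in the
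    interior of $K$;
  \item[(C)] $f$ is injective.
  \end{itemize}
\end{Proposition}

\begin{proof}
  \emph{Step 1: passing to a Heisenberg group.} Choose $V'$ so that
  $V_1=\CC^{2k}\oplus T\oplus T^*\oplus V'$ has dimension $2n-2$. Let
  $G_1$ be its Heisenberg group and $\theta_1$ its contact form. In the
  Darboux coordinates $(v_j,w_j)$ of $V_1$, we have
  $\theta_1=\diff(z-\frac12v\cdot w)+w\cdot\diff v$. The formulas
  \[
  q_1=z-\tfrac12v\cdot w,\qquad p_1=s,\qquad q_{j+1}=v_j,\qquad
  p_{j+1}=sw_j
  \]
  identify $(0,\infty)\times G_1$ with the half-space $\{p_1>0\}$, and
  $s\theta_1$ with $\lambda$. The sets $\{s\}\times\zeta B$, for
  $\zeta\in G_1$, become the translates of a coordinate subspace $E$
  of dimension $5k+2$. After a translation we may assume that $K$ lies
  in the half-space.

  Let $u=(u_1,\dots,u_N)$ be the coordinates of $\R^{2n}$ that vanish
  on $E$. By the hypothesis on $\gamma$, there is a smooth
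  $\R^N$-valued map $y$, compactly supported in the half-space, such
  that $y\cdot\diff u=-\gamma/s$ on $K$. Let $G$ be the Heisenberg
  group of $V=V_1\oplus\R^N_u\oplus\R^N_y$. Define
  \[
  F\colon(0,\infty)\times G_1\to G,\qquad
  F(s,\zeta)=\zeta\cdot u(s,\zeta)\cdot y(s,\zeta).
  \]
  Fix $\xi_*\in\Xi$ and a large integer $\nu_0$. For $\nu\geq\nu_0$,
  set
  \[
  (x_\nu,\xi_\nu)=\Psi^{\nu-\nu_0}(\delta^{\nu_0}F,\xi_*),\qquad
  F_\nu=\delta^{-\nu}x_\nu .
  \]
  Then $F_{\nu_0}=F$ and
  $F_{\nu+1}=F_\nu\cdot\delta^{-\nu}g(x_\nu,\xi_\nu)$. Since $B$
  commutes with $\R^N_u$ and $\R^N_y$, we can write
  $F_\nu=\zeta_\nu\cdot u\cdot y$, with the same functions $u,y$ and
  with $\zeta_\nu\in\zeta B$. We define
  $f_\nu(s,\zeta)=(s,\zeta_\nu)$. By \eqref{eq:theta},
  $F_\nu^*\theta=\zeta_\nu^*\theta_1+y\cdot\diff u$, so that
  \begin{equation}
    \label{eq:error}
    f_\nu^*\lambda-\gamma=s\,F_\nu^*\theta\qquad\text{on }K.
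  \end{equation}
  The parameters will be chosen in the order $\eta$, $M$, $\nu_0$.

  \emph{Step 2: convergence.} Constants $C'$ may depend on everything
  except $\nu$. Lemma~\ref{lem:norm} gives
  $|Dx_\nu|\leq C'(CM\mu)^\nu$ on $K$. Applying $\delta^{-\nu}$, we get
  \[
  |F_\nu^*\theta|\leq C'(C\mu/M)^\nu,\qquad
  |DF_\nu|\leq C'(C\mu M^{2\eta})^\nu .
  \]
  For $M$ large, the first bound and \eqref{eq:error} prove (B). Since
  $g$ is bounded and $B$-valued,
  \[
  \dist(F_{\nu+1},F_\nu)\leq CM^{-(1-\eta)\nu}.
  \]
  So $F_\nu$ converges uniformly, and the limit is as close to $F$ as
  we wish if $\nu_0$ is large. In particular the sets $F_\nu(K)$ lie in
  a fixed compact set, where the left invariant metric and the
  Euclidean coordinates are comparable. By interpolation, the
  $\Lip^\alpha(K)$ norm of $f_{\nu+1}-f_\nu$ is at most
  \[
  C'\Bigl(M^{-(1-\eta)(1-\alpha)}\,(C\mu M^{2\eta})^\alpha\Bigr)^\nu .
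  \]
  As $\alpha<(k+1)/(k+2)$, we can fix $\eta$ so small that
  \[
  \alpha\Bigl(\frac1{k+1}+2\eta\Bigr)<(1-\eta)(1-\alpha).
  \]
  These norms are then summable for $M$ large, which proves (A).

  \emph{Step 3: injectivity.} The map $f$ preserves each leaf
  $\{s\}\times\zeta B$, and $u$ is constant on such a leaf. Fix one,
  and parametrize it by $b\mapsto(s,\zeta b)$, $b\in B$. Along it,
  \[
  x_\nu=c_\nu\cdot b_\nu\cdot y_\nu,
  \]
  where $c_\nu=\delta^\nu(\zeta\cdot u)$ is constant, $b_\nu\in B$ and
  $y_\nu=M^{(1-2\eta)\nu}y$. We give $B$ its own left invariant
  Riemannian distance, for which $\delta^{-1}$ is
  $M^{-(1-\eta)}$-Lipschitz. We prove by induction that, for a small
  $\varepsilon_0>0$ independent of $M$,
  \begin{itemize}
  \item[$(*)$] $b\mapsto b_\nu$ is a diffeomorphism of $B$, and
    $y_\nu$ and $\xi_\nu$, as functions of $b_\nu$, have derivatives of
    norm at most $\varepsilon_0$.
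  \end{itemize}
  For $\nu=\nu_0$, the function $\xi_\nu$ is constant, and the
  derivative of $y_\nu$ is at most $M^{-\eta\nu_0}$ times that of $y$.
  Since $y$ has compact support, $(*)$ holds on all leaves when $\nu_0$
  is large.

  Assume $(*)$. Then $b_{\nu+1}=\delta\chi_\nu(b_\nu)$, where
  \[
  \chi_\nu(b)=b\cdot g\bigl(c_\nu\,b\,y_\nu(b),\,\xi_\nu(b)\bigr).
  \]
  The differential of $\chi_\nu$ differs by at most $C\varepsilon_0$
  from the restriction of $D\Phi_{\xi_\nu}$ to $\frb$. By
  Proposition~\ref{prop:corr}(A) and compactness, that restriction is
  an automorphism of $\frb$ with uniformly bounded inverse. For
  $\varepsilon_0$ small, it follows that
  $|(D\chi_\nu)^{-1}|\leq C$. As $B$ is complete and simply connected,
  Hadamard's theorem shows that $\chi_\nu$ is a diffeomorphism with
  $C$-Lipschitz inverse. Thus $b_\nu$ is a
  $CM^{-(1-\eta)}$-Lipschitz function of $b_{\nu+1}$. As functions of
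  $b_{\nu+1}$, the maps $y_{\nu+1}=M^{1-2\eta}y_\nu$ and $\xi_{\nu+1}$
  then have derivatives bounded by $CM^{-\eta}\varepsilon_0$ and
  $CM^{-(1-\eta)}$ respectively. For $M$ large this completes the
  induction.

  Now take two points $b,b'$ of the leaf. For $M$ large, the preceding
  Lipschitz bound gives
  \[
  \dist(b_{\nu+1},b_{\nu+1}')\geq2\dist(b_\nu,b_\nu').
  \]
  On the other hand, $f(s,\zeta b)=(s,\zeta b_\infty)$ with
  $b_\infty=\lim_\nu\delta^{-\nu}b_\nu$. Each $\chi_\nu$ moves points
  by a bounded distance, so
  \[
  \dist(\delta^\nu b_\infty,b_\nu)\leq
  C\sum_{j\geq0}M^{-(1-\eta)j}\leq C .
  \]
  If $b_\infty=b_\infty'$, the sequence $\dist(b_\nu,b_\nu')$ is
  therefore bounded. It must then vanish, and $b=b'$.
\end{proof}

\section{Making a foliation isotropic}
\label{sec:iso}

Proposition~\ref{prop:iter} applies to embeddings for which the
preimages of the translates of $E$ are isotropic. The next result,
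which involves only smooth maps, shows that this situation can always
be reached by a uniformly small perturbation.

\begin{Proposition}
  \label{prop:iso}
  Let $E\subset\R^{2n}$ be a linear subspace of dimension $r$, with
  $n\geq2r+2$. Let $f_0\colon\ball\to\R^{2n}$ be a smooth embedding,
  $K$ a closed ball whose interior contains $f_0(\ball)$, and
  $\varepsilon>0$. There are a diffeomorphism $\phi$ of $\R^{2n}$ and
  a smooth function $S$ such that
  \begin{itemize}
  \item[(A)] $|\phi^{-1}-f_0|\leq\varepsilon$ on $\ball$;
  \item[(B)] $\phi^*\lambda-\diff S$ vanishes on $E$ at each point of
    $K$.
  \end{itemize}
\end{Proposition}

\begin{proof}
  Let $W_0$ be the span of the coordinate axes $q_1,\dots,q_{r+1}$,
  and $W_1$ that of $q_{r+2},\dots,q_{2r+2}$. Let $P_0,P_1$ be the
  orthogonal projections onto them. We say that a diffeomorphism
  $\phi$ is \emph{directed along $W_i$} if, at each point of $K$,
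  \[
  |X-P_iX|\leq\tfrac1{10}|X|\qquad\text{for all }X\in D\phi(E).
  \]
  In that case, if $\psi$ is a diffeomorphism with
  $|D\psi-I|\leq1/10$, then $P_iD(\psi\circ\phi)$ is injective on $E$
  over $K$.

  Choose a linear isomorphism $A$ with $A(E)\subset W_0$ such that
  $A\circ f_0$ preserves orientation. By the disc theorem \cite{Pal},
  two orientation-preserving smooth embeddings of $\ball$ in $\R^{2n}$
  differ by a compactly supported ambient isotopy. Cutting the isotopy
  into short pieces, we find that $f_0^{-1}$ is the restriction of
  \[
  \phi_*=\psi_m\circ\dots\circ\psi_1\circ A,
  \]
  where $m\geq1$, each $\psi_j$ is a compactly supported
  diffeomorphism, and $|D\psi_j-I|\leq1/10$. We shall insert a small
  shear after each $\psi_j$.

  Suppose that $\phi$ is a diffeomorphism such that $P_0D\phi$ is
  injective on $E$ over $K$. Let $X_1,\dots,X_r$ be the images under
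  $\phi$ of constant vector fields forming a basis of $E$. The vectors
  $P_0X_l$ are independent on a neighborhood $O$ of $\phi(K)$. Regard
  them as vector fields on $O\times(W_0/\Z^{r+1})$, tangent to the
  torus, and let $a^0$ be the map given by Lemma~\ref{lem:imm}, with
  values in $W_1\simeq\R^{r+1}$. Take $\rho\in C_c^\infty(O)$ equal to
  $1$ near $\phi(K)$, and put, for large $\tau$,
  \[
  a(x)=\tau^{-1}\rho(x)\,a^0(x,\tau^2P_0x).
  \]
  Near $\phi(K)$ we have
  \begin{equation}
    \label{eq:big}
    X_la=\tau\,(P_0X_l)a^0+O(\tau^{-1}),
  \end{equation}
  and the vectors $(P_0X_l)a^0$ are uniformly independent. We use $a$
  in two ways.

  \emph{First shear.} The map $\Sigma(x)=x+a(x)$ preserves each fiber
  of $P_0$, and on these fibers it tends to the identity in $C^1$,
  uniformly, as $\tau\to\infty$. For large $\tau$ it is therefore a
  diffeomorphism uniformly close to the identity. By \eqref{eq:big},
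  $\Sigma\circ\phi$ is directed along $W_1$.

  \emph{Second shear.} Let $q'$ be the coordinates of $W_1$ and $p'$
  their conjugates. Let $\Sigma'$ add $a$ to $q'$ and a map $b$ to
  $p'$. Then
  \[
  \Sigma'^*\lambda=\lambda+b\cdot\diff(q'+a)-a\cdot\diff p'
  +\diff(a\cdot p').
  \]
  Near $\phi(K)$, take for $b$ the solution of least norm of the
  linear system
  \[
  b\cdot X_l(q'+a)=a\cdot X_lp'-\lambda(X_l)\qquad(1\leq l\leq r),
  \]
  and extend it with a fixed cutoff. By \eqref{eq:big}, the system has
  rank $r$ for large $\tau$, and
  $b(x)=\tau^{-1}b^0(x,\tau^2P_0x,\tau^{-1})$. Here $b^0$ is compactly
  supported in its first variable, periodic in the second, and smooth
  up to $\tau^{-1}=0$. As before, $\Sigma'$ is a diffeomorphism
  uniformly close to the identity. By construction,
  $\Sigma'\circ\phi$ satisfies (B) with $S=(a\cdot p')\circ\phi$.

  Both constructions work equally with $W_0$ and $W_1$ exchanged.
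  Start from $A$, which is directed along $W_0$. Insert a shear of the
  first kind after each of $\psi_1,\dots,\psi_{m-1}$, so that the
  partial compositions are directed alternately along $W_1$ and $W_0$.
  Insert a shear of the second kind after $\psi_m$. The resulting
  diffeomorphism $\phi$ satisfies (B). It is as uniformly close to
  $\phi_*$ as we wish, because the $\psi_j$ are Lipschitz. Since
  $\phi_*^{-1}$ is Lipschitz, $\phi^{-1}$ is then uniformly close to
  $\phi_*^{-1}$, which gives (A).
\end{proof}

\section{Main result}
\label{sec:main}

\begin{Theorem}
  \label{thm:main}
  Let $\ball\subset\R^{2n}$ be a closed ball.
  \begin{itemize}
  \item[(A)] Let $k\geq1$ be an integer, $n\geq10k+6$ and
    $1/2<\alpha<(k+1)/(k+2)$. Every smooth embedding
    $\ball\to\R^{2n}$ is a uniform limit of $\alpha$-H\"older
    symplectic embeddings.
  \item[(B)] Let $n\geq1$ and $\alpha>(n+1)/(n+2)$. Every
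    $\alpha$-H\"older symplectic embedding of $\ball$ preserves
    Lebesgue measure in the interior. A smooth embedding that is a
    uniform limit of such maps has Jacobian determinant $1$.
  \end{itemize}
  In particular, the bounds \eqref{eq:bounds} hold.
\end{Theorem}

\begin{proof}
  (A). Let $f_0$ be a smooth embedding and $\varepsilon>0$. Let $K$ be
  a closed ball whose interior contains the closed
  $\varepsilon$-neighborhood of $f_0(\ball)$. Take the subspace $E$ of
  Proposition~\ref{prop:iter}. Its dimension $r=5k+2$ satisfies
  $n\geq2r+2$, so Proposition~\ref{prop:iso} provides $\phi$ and $S$.
  Apply Proposition~\ref{prop:iter} to
  $\gamma=\phi^*\lambda-\diff S$.

  The smooth maps $f_\nu\circ\phi^{-1}$ converge in
  $\Lip^\alpha(\ball)$ to $f\circ\phi^{-1}$. This map is injective and
  within $2\varepsilon$ of $f_0$. In the interior of $\ball$,
  \[
  (f_\nu\circ\phi^{-1})^*\omega\longrightarrow
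  (\phi^{-1})^*\diff\gamma=\omega .
  \]
  By Lemma~\ref{lem:closure}, $f\circ\phi^{-1}$ is symplectic.

  (B). The first statement is Theorem~\ref{thm:liouville}. Both sides
  of \eqref{eq:degree} pass to uniform limits. For a smooth embedding,
  \eqref{eq:degree} says that the Jacobian determinant is $1$.

  Finally, for $n\geq16$, the integer $k=\lfloor(n-6)/10\rfloor$
  satisfies $k\geq1$ and $k+2\geq(n+5)/10$. Thus (A) gives the lower
  bound in \eqref{eq:bounds}, and (B) gives the upper bound.
\end{proof}

\begin{Corollary}
  Let $1/2<\alpha<1$ and $n>10/(1-\alpha)-5$. Then every closed ball
  of $\R^{2n}$ has an $\alpha$-H\"older symplectic embedding into any
  nonempty open subset of $\R^{2n}$. Moreover, some smooth embeddings
  that are not symplectic are uniform limits of $\alpha$-H\"older
  symplectic embeddings.
\end{Corollary}

\begin{proof}
  The hypothesis gives $n\geq16$ and $\alpha<1-10/(n+5)$. Apply
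  Theorem~\ref{thm:main}(A) to a homothety of small ratio whose image
  lies in the open set.
\end{proof}

For squeezing alone, the exponents $\alpha<(k+1)/(k+2)$ are already
reached when $n\geq5k+2$. Indeed, Proposition~\ref{prop:iso} can then
be replaced by a strongly expanding linear map $\phi$ that sends $E$
into $\{q=0\}$, since $\phi^*\lambda$ vanishes on $E$.

\begin{Empty}[Open problems]
  We have determined the order of $1-\alpha_n$ but not its value, and
  we have made no attempt to optimize the constant $10$. The bounds
  \eqref{eq:bounds} leave open whether $n(1-\alpha_n)$ tends to $1$.
  Above the exponent $(n+1)/(n+2)$, Theorem~\ref{thm:liouville}
  recovers only the volume constraint. We do not know whether, in a
  fixed dimension $2n\geq4$, non-squeezing holds for $\alpha$ close
  enough to $1$, or for Lipschitz symplectic embeddings.
\end{Empty}

\end{document}
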